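\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathrm g}
\newcommand{\dd}{\mathrm d}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Maxvol}{\operatorname{Maxvol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
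\numberwithin{equation}{section}

\title[Maximal volume of complex hyperbolic surfaces]{Extremality and rigidity for the volume\\ of complex hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C20, 53C23, 53C24, 53C35, 53C43}

\begin{document}

\begin{abstract}
The maximal volume of a closed manifold is the supremum of the volumes of its Riemannian metrics with $\sec\leq-1$. We prove that on a closed complex hyperbolic surface it is attained by the locally symmetric metric, and by no other. More generally, every closed $4$-manifold with $\sec\leq-1$ that is dominated by a K\"ahler surface has volume at most $\pi^2\chi/6$, with equality only if it is complex hyperbolic. The proof applies the Finsler--Thorpe trick both to the Chern--Gauss--Bonnet integrand and to the Siu--Sampson formula for harmonic maps, where the resulting error term is a Jacobian.
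\end{abstract}

\maketitle

\section{Introduction}

Enlarging a negatively curved manifold by a homothety brings its curvature closer to zero, so an upper bound $\sec\leq-1$ should limit how large a closed manifold of given topology can be. The optimal limit is the \emph{maximal volume}
\begin{equation*}
\Maxvol(M)=\sup\big\{\Vol(M,\g) : \sec_\g\leq-1\big\},
\end{equation*}
see \cite{BCG99}, a counterpart to the minimal volume of Gromov~\cite{gromov}. If $M$ carries a negatively curved locally symmetric metric $\g_0$, scaled to have maximum sectional curvature $-1$, then the basic problem is to decide whether
\begin{equation}\label{eq:problem}
\sec_\g\leq-1\quad\text{ implies }\quad \Vol(M,\g)\leq\Vol(M,\g_0),
\end{equation}
and whether equality characterizes $\g_0$.

For surfaces, \eqref{eq:problem} follows from the Gauss--Bonnet Theorem. In dimensions $n\geq3$, the \emph{real Schwarz lemma} of Besson, Courtois, and Gallot~\cite{BCG99} states that a map $f\colon (N,\g_N)\to (M,\g)$ between closed oriented $n$-manifolds, with $\sec_\g\leq-1$, satisfies
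\begin{equation}\label{eq:schwarz}
|\deg f|\,\Vol(M,\g)\leq\left(\frac{h(\g_N)}{n-1}\right)^{n}\Vol(N,\g_N),
\end{equation}
where $h$ is the volume entropy. Taking $(N,\g_N)=(M,\g_0)$ solves the problem for real hyperbolic manifolds. All other rank one symmetric spaces of noncompact type have $h>n-1$, and, as far as we know, \eqref{eq:problem} has remained open for all of their closed quotients. The first case is that of \emph{complex hyperbolic surfaces}, by which we mean closed Riemannian $4$-manifolds covered by $\C H^2$, normalized so that $-4\leq\sec\leq-1$. They have $h=4$, so \eqref{eq:schwarz} gives \eqref{eq:problem} only up to a factor of $(4/3)^4\approx3.16$. Milnor's estimate for the Chern--Gauss--Bonnet integrand, see \cite{chern}, loses a factor of $8$.

In this paper, we solve the problem for complex hyperbolic surfaces, which completes its solution in dimension $4$. We build on an idea that Bettiol and Goodman~\cite{BG} used to study area-extremality for scalar curvature. By the \emph{Finsler--Thorpe trick} (\Cref{prop:FT}), a curvature operator with $\sec\geq0$ in dimension $4$ becomes positive-semidefinite after adding a multiple $\tau\,*$ of the Hodge star. Hence, a Bochner argument designed for semidefinite curvature operators still works under a sectional curvature bound, provided one can control the term contributed by $\tau\,*$. In \cite{BG}, this is done for a twisted Dirac operator, assuming that $\tau$ does not change sign. We do it for harmonic maps from K\"ahler surfaces, where no assumption on $\tau$ is needed.

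\subsection{Main results}
We begin with the solution to \eqref{eq:problem}.

\begin{mainthm}\label{thm:A}
Let $(M_0,\g_0)$ be a complex hyperbolic surface. If $(M,\g)$ is a closed Riemannian manifold with $\sec\leq-1$ that is homotopy equivalent to $M_0$, then
\[\Vol(M,\g)\leq\Vol(M_0,\g_0),\]
with equality if and only if $(M,\g)$ and $(M_0,\g_0)$ are isometric. In particular, $\Maxvol(M_0)=\frac{\pi^2}{6}\chi(M_0)$.
\end{mainthm}

The metric $\g$ need not be K\"ahler or close to $\g_0$, and no lower curvature bound is imposed. The topological hypothesis can also be weakened. We say that a closed orientable $4$-manifold $M$ is \emph{dominated by a K\"ahler surface} if there is a continuous map $X\to M$ of nonzero degree from a compact K\"ahler surface $X$.

\begin{mainthm}\label{thm:B}
If $(M^4,\g)$ has $\sec\leq-1$ and is dominated by a K\"ahler surface, then
\[\Vol(M,\g)\leq\tfrac{\pi^2}{6}\,\chi(M),\]
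with equality if and only if $(M,\g)$ is a complex hyperbolic surface.
\end{mainthm}

Together with the entropy rigidity theorem of \cite{BCG95}, Theorem~\ref{thm:A} yields the sharp form of \eqref{eq:schwarz} for targets of complex hyperbolic type, in which $n-1=3$ becomes $4$.

\begin{maincor}\label{cor:C}
Let $(M,\g)$ be as in Theorem~\ref{thm:A}. If $(N,\g_N)$ is a closed oriented Riemannian $4$-manifold and $f\colon N\to M$ has nonzero degree, then
\[|\deg f|\,\Vol(M,\g)\leq\left(\frac{h(\g_N)}{4}\right)^{4}\Vol(N,\g_N).\]
Equality holds if and only if $(M,\g)$ is a complex hyperbolic surface and $f$ is homotopic to a covering map that is a local homothety.
\end{maincor}

For the identity map of $(M,\g)$, this recovers the complex hyperbolic surface case of Hamenst\"adt's theorem~\cite{hamenstadt}: $h(\g)\geq4$, with equality only if $\g$ is locally symmetric.

Earlier results that single out $\C H^2$ by its curvature involve pinching. By work of Ville~\cite{ville}, extended to K\"ahler manifolds of all complex dimensions $\geq2$ by Hern\'andez~\cite{hernandez} and Yau and Zheng~\cite{YZ}, no metric on a complex hyperbolic surface is negatively curved and strictly $\frac14$-pinched. Our last result shows that such pinching is impossible even on average. Denote by $\sec_{\min}$ and $\sec_{\max}$ the functions on $M$ given by the least and greatest sectional curvature at each point.

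\begin{mainthm}\label{thm:D}
If $(M^4,\g)$ has $\sec\leq0$ and is dominated by a K\"ahler surface, then
\[\int_M\sec_{\min}\leq4\int_M\sec_{\max}\qquad\text{and}\qquad\int_M\scal\leq24\int_M\sec_{\max}.\]
Equality holds in the second inequality if and only if $(M,\g)$ is flat or homothetic to a complex hyperbolic surface.
\end{mainthm}

Our methods are specific to dimension $4$. They do not address \eqref{eq:problem} for quotients of $\C H^m$, $m\geq3$, or of the quaternionic and Cayley hyperbolic spaces.

\subsection{Outline of proofs}
Suppose $\sec\leq-1$, and write the curvature operator of $(M,\g)$ as $R=-\Id-P$, so that $P$ has $\sec\geq0$. Let $f\colon X\to M$ be a harmonic map of positive degree from a K\"ahler surface, and let $\sigma$ be the image under $\dd f$ of a unit $2$-vector of type $(2,0)$. The formula of Siu~\cite{siu} and Sampson~\cite{sampson} implies that $\int_X\langle R\sigma,\overline\sigma\rangle\geq0$. In \cite{hernandez,YZ}, pinching is used to make this integrand nonpositive. In our setting it has no sign, and we use the formula to measure how far $P$ is from being positive-semidefinite.

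In Section~\ref{sec:pointwise}, we use the Finsler--Thorpe trick to find a function $t$ on $M$ such that $\langle (P+t\,*)\sigma,\overline\sigma\rangle\geq0$ for all decomposable complex $2$-vectors $\sigma$. The error term $\langle *\sigma,\overline\sigma\rangle$ is the Jacobian of $f$. Therefore, the degree formula eliminates the unknown map $f$, leaving the inequality
\[\int_M t\geq\Vol(M,\g).\]
A second application of the Finsler--Thorpe trick bounds the Chern--Gauss--Bonnet integrand from below in terms of $t_+=\max\{t,0\}$, giving
\[8\pi^2\chi(M)\geq\int_M\big(6+12\,t_++30\,t_+^2\big)\geq48\Vol(M,\g).\]
This proves the inequality in Theorem~\ref{thm:B}. The equality case and Theorem~\ref{thm:A} are treated in Section~\ref{sec:volume}, and Corollary~\ref{cor:C} and Theorem~\ref{thm:D} in Section~\ref{sec:further}. The Finsler--Thorpe trick was previously applied to characteristic numbers, under pinching assumptions, by Bettiol, Kummer, and Mendes~\cite{BKM-geography}.

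\section{Preliminaries}\label{sec:prelim}

This section sets up notation and states the classical results used later. All manifolds are connected, all metrics are smooth, and $V$ is an oriented real inner product space of dimension $4$.

\subsection{Algebraic curvature operators}
The Hodge star $*\colon\wedge^2V\to\wedge^2V$ is defined by $\alpha\wedge\beta=\langle*\alpha,\beta\rangle\,e_1\wedge e_2\wedge e_3\wedge e_4$, where $\{e_i\}$ is an oriented orthonormal basis. It is a symmetric involution, whose eigenspaces $\wedge^2_\pm V$ have dimension $3$. An \emph{algebraic curvature operator} is a symmetric endomorphism $P$ of $\wedge^2V$ that satisfies the first Bianchi identity, which in dimension $4$ reads $\tr(*P)=0$. We set $\sec_P(x\wedge y)=\langle P(x\wedge y),x\wedge y\rangle$ for orthonormal $x,y\in V$.

\begin{proposition}[Finsler--Thorpe trick \cite{finsler,thorpe}]\label{prop:FT}
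An algebraic curvature operator $P$ on $V$ has $\sec_P\geq0$ if and only if $P+\tau\,*\succeq0$ for some $\tau\in\R$.
\end{proposition}

We also need Berger's inequality~\cite{berger}: for every orthonormal basis $\{e_i\}$ of $V$,
\begin{equation}\label{eq:berger}
|\langle P(e_1\wedge e_2),e_3\wedge e_4\rangle|\leq\tfrac23\,(\max\sec_P-\min\sec_P).
\end{equation}

The notation $P=\diag(a_1,a_2,a_3\,;\,c_1,c_2,c_3)$ means that $P$ preserves $\wedge^2_+V$ and $\wedge^2_-V$, and has eigenvalues $a_i$ and $c_i$ on them, respectively. Since $\mathsf{SO}(4)$ acts on $\wedge^2_+V\oplus\wedge^2_-V$ as $\mathsf{SO}(3)\times\mathsf{SO}(3)$, this determines $P$ up to isometries of $V$. For instance, with the complex orientation, the curvature operator of $\C H^2$ is
\begin{equation}\label{eq:CH2}
R_{\C H^2}=-\diag(0,0,6\,;\,2,2,2).
\end{equation}

\subsection{Complex 2-vectors}
We extend inner products complex bilinearly, and endomorphisms complex linearly. For a symmetric endomorphism $Q$ of $\wedge^2V$ and $\sigma=\alpha+i\beta\in\wedge^2V\otimes\C$, we write
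\[Q[\sigma]:=\langle Q\sigma,\overline\sigma\rangle=\langle Q\alpha,\alpha\rangle+\langle Q\beta,\beta\rangle,\qquad J(\sigma):=\langle*\sigma,\overline\sigma\rangle.\]
Note that $|J(\sigma)|\leq\|\sigma\|^2:=\langle\sigma,\overline\sigma\rangle$. We call $\sigma$ \emph{decomposable} if $\sigma=z\wedge w$ for some $z,w\in V\otimes\C$. In this case $\sigma\wedge\sigma=0$, so
\begin{equation}\label{eq:decomposable}
\langle*\alpha,\alpha\rangle=\langle*\beta,\beta\rangle=\tfrac12J(\sigma),\qquad\langle*\alpha,\beta\rangle=0.
\end{equation}

\subsection{Integral formulas in dimension four}
Let $(M^4,\g)$ be closed and oriented. Its curvature tensor $R_{x,y}=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and curvature operator $R$ are related by $\langle R_{x,y}z,w\rangle=\langle R(x\wedge y),w\wedge z\rangle$, and $\scal=2\tr R$. The diagonal blocks of $R$ on $\wedge^2_\pm TM$ are $W^\pm+\frac{\scal}{12}\Id$, where $W^\pm$ are the halves of the Weyl tensor, and the off-diagonal blocks vanish if and only if $\g$ is Einstein. The Chern--Gauss--Bonnet formula, see \cite[Chap.~6]{besse}, is
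\begin{equation}\label{eq:CGB}
8\pi^2\chi(M)=\int_M\tr\big((*R)^2\big).
\end{equation}
By \eqref{eq:CH2}, the integrand equals $48$ on a complex hyperbolic surface $(M_0,\g_0)$, so
\begin{equation}\label{eq:volCH2}
\Vol(M_0,\g_0)=\tfrac{\pi^2}{6}\,\chi(M_0).
\end{equation}
If $\g$ is Einstein, then integrating Derdzi\'nski's Weitzenb\"ock formula~\cite{derdzinski}, see also \cite[Chap.~16]{besse}, gives
\begin{equation}\label{eq:weyl}
2\int_M\|\nabla W^+\|^2=\int_M\Big(36\det W^+-\scal\,\tr\big((W^+)^2\big)\Big).
\end{equation}

\subsection{Harmonic maps from K\"ahler surfaces}
Let $X$ be a compact K\"ahler surface with its complex orientation, and let $f\colon X\to(M^4,\g)$ be smooth. Take a local unitary frame
\[Z_1=\tfrac1{\sqrt2}(e_1-ie_2),\qquad Z_2=\tfrac1{\sqrt2}(e_3-ie_4)\]
of $T^{1,0}X$, and set $f_a=\dd f(Z_a)$ and $f_{a\bar b}=\nabla\dd f(Z_a,\overline Z_b)$. The decomposable $2$-vector $\sigma_f:=f_1\wedge f_2$ is independent of the frame up to a unit complex factor, so $R[\sigma_f]$ and $J(\sigma_f)$ are functions on $X$. Since $Z_1\wedge Z_2\wedge\overline Z_1\wedge\overline Z_2=e_1\wedge e_2\wedge e_3\wedge e_4$, we have
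\begin{equation}\label{eq:jacobian}
J(\sigma_f)=\Jac f,
\end{equation}
where the signed Jacobian is defined by $f^*\mathrm{vol}_M=(\Jac f)\,\mathrm{vol}_X$.

By the Eells--Sampson Theorem~\cite{ES}, if $M$ is closed and has $\sec\leq0$, then every continuous map $X\to M$ is homotopic to a smooth harmonic map. The following identity requires no curvature assumption. We include its proof to fix the signs.

\begin{proposition}[Siu~\cite{siu}, Sampson~\cite{sampson}]\label{prop:SS}
If $f\colon X\to M$ is harmonic, then
\[2\int_XR[\sigma_f]=\int_X\sum_{a,b}\|f_{a\bar b}\|^2\geq0.\]
\end{proposition}

\begin{proof}
The complex vector field $Y=\sum_{a,b}\langle f_a,f_{b\bar a}\rangle\overline Z_b$ does not depend on the unitary frame. As $f_{b\bar a}=\overline{f_{a\bar b}}$ and $X$ is K\"ahler,
\[\operatorname{div}Y=\sum_{a,b}\|f_{a\bar b}\|^2+\sum_{a,b}\big\langle f_a,(\nabla^2_{\overline Z_b,\overline Z_a}\dd f)(Z_b)\big\rangle.\]
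The curvature of $X$ vanishes on $\overline Z_b\wedge\overline Z_a$, so the Ricci identity reads
\[(\nabla^2_{\overline Z_b,\overline Z_a}\dd f)(Z_b)=(\nabla^2_{\overline Z_a,\overline Z_b}\dd f)(Z_b)+R_{\overline{f_b},\overline{f_a}}f_b.\]
Summed over $b$, the first term on the right is a derivative of $\sum_bf_{b\bar b}$, which vanishes because $f$ is harmonic. Moreover, $\langle R_{\overline{f_b},\overline{f_a}}f_b,f_a\rangle=-R[f_a\wedge f_b]$. Thus $\operatorname{div}Y=\sum_{a,b}\|f_{a\bar b}\|^2-2R[\sigma_f]$, and the claim follows by integration.
\end{proof}

\section{Pointwise inequalities}\label{sec:pointwise}

Throughout this section, $P$ is an algebraic curvature operator on $V$ with $\sec_P\geq0$, and $\tau\in\R$ is any number such that $P+\tau\,*\succeq0$, as given by Proposition~\ref{prop:FT}. We introduce a refinement of $\tau$ adapted to Proposition~\ref{prop:SS}, and compare it with the terms that appear in \eqref{eq:CGB}.

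\begin{definition}\label{def:t}
The \emph{complex Thorpe multiplier} of $P$ is
\[t(P):=\sup\left\{-\frac{P[\sigma]}{J(\sigma)}\;:\;\sigma\in\wedge^2V\otimes\C\text{ is decomposable and }J(\sigma)>0\right\}.\]
We also set $t_+(P):=\max\{t(P),0\}$.
\end{definition}

As a supremum of linear functions, $t(P)$ is lower semicontinuous in $P$. Testing with $\sigma=(e_1+ie_2)\wedge(e_3+ie_4)$, for which $J(\sigma)=\|\sigma\|^2$, shows that $t(P)\geq-\|P\|$, where $\|P\|$ is the operator norm.

Although only $2$-vectors with $J(\sigma)>0$ appear in Definition~\ref{def:t}, the next lemma covers all signs of $J(\sigma)$. This matters because the Jacobian of a harmonic map may change sign.

\begin{lemma}\label{lem:multiplier}
We have $t(P)\leq\tau$, and $P[\sigma]+t(P)J(\sigma)\geq0$ for all decomposable $\sigma$.
\end{lemma}

\begin{proof}
Since $P[\sigma]+\tau J(\sigma)\geq0$ for all $\sigma$, we have $t(P)\leq\tau$. If $J(\sigma)>0$, the second claim holds by definition. If $J(\sigma)\leq0$, then $P[\sigma]+t(P)J(\sigma)\geq P[\sigma]+\tau J(\sigma)\geq0$.
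\end{proof}

Our main algebraic estimate sharpens Milnor's inequality $\tr\big((*P)^2\big)\geq0$.

\begin{lemma}\label{lem:quadratic}
We have $\tr\big((*P)^2\big)\geq30\,t_+(P)^2$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$, let $Q=P+\tau*+\,\varepsilon\Id\succ0$. Since $\tr(*P)=0$ and $\tr *=0$,
\begin{equation}\label{eq:traces}
\tr(*Q)=6\tau,\qquad\lim_{\varepsilon\to0}\tr\big((*Q)^2\big)=\tr\big((*P)^2\big)+6\tau^2.
\end{equation}
The quadratic form of $Q$ is positive-definite and that of $*$ has signature $(3,3)$, so they can be diagonalized simultaneously. That is, there are linear coordinates $(x_1,x_2,x_3,y_1,y_2,y_3)$ on $\wedge^2V$, not necessarily orthonormal, in which
\[\langle*\xi,\xi\rangle=\sum_jx_j^2-\sum_jy_j^2,\qquad\langle Q\xi,\xi\rangle=\sum_j\mu_jx_j^2+\sum_j\nu_jy_j^2,\]
with $0<\mu_1\leq\mu_2\leq\mu_3$ and $\nu_j>0$. The eigenvalues of $*Q=*^{-1}Q$ are $\mu_j$ and $-\nu_j$, hence
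\begin{equation}\label{eq:eigenvalues}
\sum_j\mu_j-\sum_j\nu_j=6\tau,\qquad\tr\big((*Q)^2\big)=\sum_j\mu_j^2+\sum_j\nu_j^2.
\end{equation}
One of $\sum_j\mu_j$ and $\sum_j\nu_j$ is at least $6|\tau|$, so $\tr\big((*Q)^2\big)\geq12\tau^2$ by the Cauchy--Schwarz inequality. By \eqref{eq:traces}, it follows that $\tr\big((*P)^2\big)\geq6\tau^2\geq0$. This proves the lemma if $t(P)\leq0$.

Suppose $t(P)>0$, and let $\sigma=\alpha+i\beta$ be decomposable, with $J(\sigma)=2$ and $s:=-\frac12P[\sigma]>0$. It suffices to show that $\tr\big((*P)^2\big)\geq30s^2$. By \eqref{eq:decomposable}, the form $\langle*\,\cdot,\cdot\rangle$ is an inner product on the plane $\Pi=\operatorname{span}\{\alpha,\beta\}$, for which $\{\alpha,\beta\}$ is an orthonormal basis. Choose another orthonormal basis $\{\alpha',\beta'\}$ of $\Pi$ for this inner product, such that $x_1(\beta')=0$. Both $\alpha'$ and $\beta'$ satisfy $\sum_jx_j^2\geq1$, so $\langle Q\alpha',\alpha'\rangle\geq\mu_1$ and $\langle Q\beta',\beta'\rangle\geq\mu_2$. The trace of a quadratic form on $\Pi$ does not depend on the orthonormal basis, hence
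\[m:=\tfrac12(\mu_1+\mu_2)\leq\tfrac12Q[\sigma]=\tau-s+\tfrac\varepsilon2\|\sigma\|^2.\]
For small $\varepsilon$, we thus have $\tau-m\geq s-\frac\varepsilon2\|\sigma\|^2>0$, and in particular $0<m<\tau$. By \eqref{eq:eigenvalues}, we also have $\mu_3\geq6\tau-2m>0$. Therefore,
\begin{align*}
\tr\big((*Q)^2\big)-6\tau^2&\geq2m^2+(6\tau-2m)^2-6\tau^2\\
&=30(\tau-m)^2+12m(3\tau-2m)\\
&\geq30\big(s-\tfrac\varepsilon2\|\sigma\|^2\big)^2.
\end{align*}
Letting $\varepsilon\to0$ and using \eqref{eq:traces} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:linear}
We have $\tr P\geq6\,t_+(P)$. Moreover, if $\tr P=6\,t(P)$, then
\[P=\tfrac16(\tr P)\,\diag(-1,-1,5\,;\,1,1,1).\]
\end{lemma}

\begin{proof}
Let $q_\pm\geq0$ be the traces of the diagonal blocks of $Q=P+\tau\,*\succeq0$ on $\wedge^2_\pm V$. Then $q_++q_-=\tr P$ and $q_+-q_-=\tr(*Q)=6\tau$. Thus $\tr P\geq6|\tau|\geq6\,t_+(P)$, by Lemma~\ref{lem:multiplier}.

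If $\tr P=6\,t(P)$, then $t(P)=\tau\geq0$ and $q_-=0$. Since $Q\succeq0$, the latter implies that $Q$ vanishes on $\wedge^2_-V$, so $*Q=Q$. By Lemma~\ref{lem:quadratic},
\[\tr(Q^2)=\tr\big((*P)^2\big)+6\tau^2\geq36\tau^2=(\tr Q)^2.\]
As $Q\succeq0$, this forces $Q$ to have rank at most one. Hence $Q=\diag(0,0,6\tau\,;\,0,0,0)$, and $P=Q-\tau\,*$ has the stated form.
\end{proof}

\begin{remark}
The operator $P=-R_{\C H^2}-\Id=\diag(-1,-1,5\,;\,1,1,1)$ has $t(P)=\tau=1$, and gives equality in Lemmas~\ref{lem:quadratic} and~\ref{lem:linear}. One cannot replace $t(P)$ with $\tau$ in Lemma~\ref{lem:quadratic}: for $P=\diag(-1,2,2\,;\,1,1,1)$, the only choice is $\tau=1$, but $\tr\big((*P)^2\big)=12$.
\end{remark}

The last estimate is needed only for Theorem~\ref{thm:D}. Its proof is the standard computation of complex sectional curvature under pinching, as in \cite{hernandez,YZ}.

\begin{lemma}\label{lem:pinching}
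We have $\max\sec_P\geq3\,t(P)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be decomposable, with $J(\sigma)>0$. By the Takagi factorization of complex symmetric matrices, the complex plane determined by $\sigma$ has a basis $\{z,w\}$ with $\langle z,w\rangle=\langle z,\overline w\rangle=0$ and $\langle z,z\rangle,\langle w,w\rangle\in\R$. This means that $z=v_1+iv_2$ and $w=v_3+iv_4$ with $v_1,\dots,v_4\in V$ pairwise orthogonal. After multiplying $\sigma$ by a complex scalar, we may assume that
\[\sigma=z\wedge w=(v_{13}-v_{24})+i\,(v_{14}+v_{23}),\qquad\text{where }v_{jk}=v_j\wedge v_k.\]
Then $\sigma\wedge\overline\sigma=4\,v_1\wedge v_2\wedge v_3\wedge v_4$, so $J(\sigma)=4\prod_j\|v_j\|$. The Bianchi identity gives
\[P[\sigma]=P[v_{13}]+P[v_{24}]+P[v_{14}]+P[v_{23}]-2\langle Pv_{12},v_{34}\rangle.\]
The first four terms are nonnegative, so \eqref{eq:berger} implies
\[-P[\sigma]\leq\tfrac43(\max\sec_P)\prod_j\|v_j\|=\tfrac13(\max\sec_P)\,J(\sigma).\qedhere\]
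\end{proof}

\section{Extremality and rigidity for volume}\label{sec:volume}

In this section, we prove Theorems~\ref{thm:A} and~\ref{thm:B}, allowing the upper curvature bound to vary from point to point. Let $(M^4,\g)$ be a closed oriented Riemannian manifold, and let $\kappa\colon M\to[0,\infty)$ be a continuous function such that $\sec\leq-\kappa$. We set
\begin{equation}\label{eq:P}
P:=-R-\kappa\Id,\qquad t:=t(P),\qquad t_+:=t_+(P).
\end{equation}
At each point, $P$ is an algebraic curvature operator with $\sec_P\geq0$. The function $t\colon M\to\R$ is lower semicontinuous, and it is bounded since $-\|P\|\leq t\leq\frac16\tr P$.

\subsection{Degree theory}
The K\"ahler surface enters only through the next lemma.

\begin{lemma}\label{lem:average}
If there is a map of positive degree from a compact K\"ahler surface $X$ to $M$, then
\[\int_Mt\geq\int_M\kappa.\]
\end{lemma}

\begin{proof}
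By the Eells--Sampson Theorem, there is a harmonic map $f\colon X\to M$ with $\deg f>0$. By Lemma~\ref{lem:multiplier}, the inequality $\|\sigma_f\|^2\geq J(\sigma_f)$, and \eqref{eq:jacobian}, at every point of $X$ we have
\[R[\sigma_f]=-P[\sigma_f]-(\kappa\circ f)\,\|\sigma_f\|^2\leq\big((t-\kappa)\circ f\big)\Jac f.\]
The degree formula $\int_X(\varphi\circ f)\Jac f=\deg f\int_M\varphi$ holds for all continuous functions $\varphi\colon M\to\R$. A bounded lower semicontinuous function is the pointwise limit of a uniformly bounded sequence of continuous functions. By dominated convergence, the degree formula therefore holds for $\varphi=t-\kappa$. Using Proposition~\ref{prop:SS}, we conclude that
\[0\leq\int_XR[\sigma_f]\leq\deg f\int_M(t-\kappa).\qedhere\]
\end{proof}

\begin{remark}
In \cite{BG}, the multiplier $\tau$ is integrated against a quadratic expression in an unknown spinor, and is controlled by assuming that it has a sign. Above, it is integrated as the pullback of a form of top degree, so only its mean value matters.
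\end{remark}

\subsection{Extremality and rigidity}
We first identify the metrics for which Lemmas~\ref{lem:linear} and~\ref{lem:average} are both sharp.

\begin{lemma}\label{lem:rigidity}
If $\tr P=6t$ almost everywhere and $\int_Mt=\int_M\kappa$, then $\kappa$ is constant. Moreover, either $\kappa=0$ and $\g$ is flat, or $(M,\kappa\,\g)$ is a complex hyperbolic surface.
\end{lemma}

\begin{proof}
Let $u=\frac16\tr P$, which is continuous and nonnegative. By Lemma~\ref{lem:linear},
\begin{equation}\label{eq:Rrigid}
R=-\kappa\Id-u\,\diag(-1,-1,5\,;\,1,1,1)
\end{equation}
almost everywhere, and hence everywhere by continuity. It follows that $\g$ is Einstein, $W^-=0$, and $W^+$ has eigenvalues $2u,2u,-4u$. In particular, $\scal=-12(\kappa+u)$ is constant. The functions $u$ and $\kappa$ have the same mean value $\bar u$, so $\scal=-24\bar u$. Now \eqref{eq:weyl} becomes
\[2\int_M\|\nabla W^+\|^2=-576\int_Mu^2(u-\bar u)=-576\int_M(u+\bar u)(u-\bar u)^2\leq0.\]
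Therefore $\nabla W^+=0$ and $u\equiv\bar u$, hence also $\kappa\equiv\bar u$. Thus $\nabla R=0$, and \eqref{eq:Rrigid} reads $R=\kappa\,R_{\C H^2}$. The conclusion follows, since a complete simply-connected manifold with $\nabla R=0$ is determined up to isometry by its curvature operator at one point.
\end{proof}

We can now prove our most general volume estimate.

\begin{theorem}\label{thm:general}
Let $(M^4,\g)$ be dominated by a K\"ahler surface, and suppose that $\sec\leq-\kappa$ for a continuous function $\kappa\colon M\to[0,\infty)$. Then
\begin{equation}\label{eq:general}
\left(\int_M\kappa\right)^{2}\leq\frac{\pi^2}{6}\,\chi(M)\Vol(M,\g).
\end{equation}
If $\kappa\not\equiv0$, then equality holds if and only if $\kappa$ is constant and $(M,\kappa\,\g)$ is a complex hyperbolic surface.
\end{theorem}

\begin{proof}
Orient $M$ so that the dominating map has positive degree. By \eqref{eq:CGB} and \eqref{eq:P},
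\begin{equation}\label{eq:chain}
\begin{aligned}
8\pi^2\chi(M)&=\int_M\Big(6\kappa^2+2\kappa\tr P+\tr\big((*P)^2\big)\Big)\\
&\geq\int_M\big(6\kappa^2+12\kappa\,t_++30\,t_+^2\big)=\int_M\big(6(\kappa+t_+)^2+24\,t_+^2\big)\\
&\geq\frac{1}{\Vol(M,\g)}\left(6\Big(\int_M(\kappa+t_+)\Big)^2+24\Big(\int_Mt_+\Big)^2\right)\\
&\geq\frac{48}{\Vol(M,\g)}\Big(\int_M\kappa\Big)^2.
\end{aligned}
\end{equation}
The first inequality follows from Lemmas~\ref{lem:quadratic} and~\ref{lem:linear}, and the second is the Cauchy--Schwarz inequality. The third holds because $\int_Mt_+\geq\int_Mt\geq\int_M\kappa\geq0$, by Lemma~\ref{lem:average}. This proves \eqref{eq:general}.

Suppose that $\kappa\not\equiv0$ and equality holds throughout \eqref{eq:chain}. From the third inequality, $t=t_+$ almost everywhere and $\int_Mt=\int_M\kappa$. From the second, $t_+$ and $\kappa+t_+$ are constant almost everywhere, so $\kappa$ is a positive constant. The first then gives $\tr P=6t$ almost everywhere, and Lemma~\ref{lem:rigidity} shows that $(M,\kappa\,\g)$ is a complex hyperbolic surface. The converse follows from \eqref{eq:volCH2}.
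\end{proof}

Theorem~\ref{thm:B} is the case $\kappa\equiv1$ of Theorem~\ref{thm:general}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Every isometry of $\C H^2$ is holomorphic or antiholomorphic, and both kinds preserve orientation in complex dimension $2$. Thus $M_0$ is orientable, and it has a covering $X\to M_0$ of degree at most $2$ by a compact K\"ahler surface. Being closed and homotopy equivalent to $M_0$, the manifold $M$ is $4$-dimensional, orientable, dominated by $X$, and has $\chi(M)=\chi(M_0)$. By Theorem~\ref{thm:B} and \eqref{eq:volCH2},
\[\Vol(M,\g)\leq\tfrac{\pi^2}{6}\chi(M_0)=\Vol(M_0,\g_0).\]
If equality holds, then $(M,\g)$ is a complex hyperbolic surface homotopy equivalent to $M_0$, so it is isometric to $(M_0,\g_0)$ by the Mostow Rigidity Theorem~\cite{mostow}.
\end{proof}

\subsection{Examples}
The following examples illustrate the scope of Theorem~\ref{thm:B}.

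\begin{example}
Fake projective planes, see \cite{PY}, are complex hyperbolic surfaces with $\chi=3$. Each of them therefore has maximal volume $\pi^2/2$.
\end{example}

\begin{example}
The K\"ahler surfaces of Mostow and Siu~\cite{MS} are negatively curved, but carry no locally symmetric metric. Every Riemannian metric with $\sec\leq-1$ on one of them has volume strictly less than $\pi^2\chi/6$. We do not determine their maximal volume.
\end{example}

\begin{example}
By \eqref{eq:CGB}, a closed oriented real hyperbolic $4$-manifold has volume $4\pi^2\chi/3$, which is eight times the bound in Theorem~\ref{thm:B}. Thus, domination by a K\"ahler surface cannot be dropped from the hypotheses.
\end{example}

\section{Entropy and average curvature}\label{sec:further}

It remains to prove Corollary~\ref{cor:C} and Theorem~\ref{thm:D}. For the former, we use the following result of Besson, Courtois, and Gallot.

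\begin{theorem}[\cite{BCG95}]\label{thm:BCG}
Let $f\colon(N,\g_N)\to(M_0,\g_0)$ be a map of nonzero degree between closed oriented Riemannian $n$-manifolds, $n\geq3$, where $\g_0$ is locally symmetric and negatively curved. Then
\[h(\g_N)^n\Vol(N,\g_N)\geq|\deg f|\,h(\g_0)^n\Vol(M_0,\g_0),\]
with equality if and only if $f$ is homotopic to a covering map that is a local homothety.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Compose $f$ with a homotopy equivalence $M\to M_0$. Since $h(\g_0)=4$, Theorems~\ref{thm:A} and~\ref{thm:BCG} give
\[|\deg f|\Vol(M,\g)\leq|\deg f|\Vol(M_0,\g_0)\leq\left(\frac{h(\g_N)}{4}\right)^4\Vol(N,\g_N).\]
The first inequality is an equality exactly when $(M,\g)$ is a complex hyperbolic surface. In that case, the equality statement of Theorem~\ref{thm:BCG} applies to $f$ itself.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Orient $M$ so that the dominating map has positive degree, and use \eqref{eq:P} with the continuous function $\kappa=-\sec_{\max}\geq0$. By Lemmas~\ref{lem:pinching} and~\ref{lem:linear},
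\[-\sec_{\min}=\kappa+\max\sec_P\geq\kappa+3t,\qquad-\scal=12\kappa+2\tr P\geq12\kappa+12t.\]
Integrating and applying Lemma~\ref{lem:average} proves both inequalities. If $\int_M\scal=-24\int_M\kappa$, then $\tr P=6t$ almost everywhere and $\int_Mt=\int_M\kappa$. By Lemma~\ref{lem:rigidity}, the manifold $(M,\g)$ is then flat or homothetic to a complex hyperbolic surface. Conversely, such manifolds satisfy $\scal=24\sec_{\max}$ at every point.
\end{proof}

\begin{thebibliography}{BCG99}

\bibitem[Ber60]{berger}
M.~Berger, \emph{Sur quelques vari\'et\'es riemanniennes suffisamment pinc\'ees}, Bull. Soc. Math. France \textbf{88} (1960), 57--71.

\bibitem[Bes87]{besse}
A.~L. Besse, \emph{Einstein manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem[BCG95]{BCG95}
G.~Besson, G.~Courtois, and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

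\bibitem[BCG99]{BCG99}
G.~Besson, G.~Courtois, and S.~Gallot, \emph{Lemme de Schwarz r\'eel et applications g\'eom\'etriques}, Acta Math. \textbf{183} (1999), 145--169.

\bibitem[BG24]{BG}
R.~G. Bettiol and M.~J. Goodman, \emph{Extremality and rigidity for scalar curvature in dimension four}, Selecta Math. (N.S.) \textbf{30} (2024).

\bibitem[BKM]{BKM-geography}
R.~G. Bettiol, M.~Kummer, and R.~A.~E. Mendes, \emph{Geography of pinched four-manifolds}, arXiv preprint (2021).

\bibitem[Che55]{chern}
S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg \textbf{20} (1955), 117--126.

\bibitem[Der83]{derdzinski}
A.~Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983), 405--433.

\bibitem[ES64]{ES}
J.~Eells and J.~H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964), 109--160.

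\bibitem[Fin36]{finsler}
P.~Finsler, \emph{\"Uber das Vorkommen definiter und semidefiniter Formen in Scharen quadratischer Formen}, Comment. Math. Helv. \textbf{9} (1936), 188--192.

\bibitem[Gro82]{gromov}
M.~Gromov, \emph{Volume and bounded cohomology}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{56} (1982), 5--99.

\bibitem[Ham90]{hamenstadt}
U.~Hamenst\"adt, \emph{Entropy-rigidity of locally symmetric spaces of negative curvature}, Ann. of Math. (2) \textbf{131} (1990), 35--51.

\bibitem[Her91]{hernandez}
L.~Hern\'andez, \emph{K\"ahler manifolds and $1/4$-pinching}, Duke Math. J. \textbf{62} (1991), 601--611.

\bibitem[Mos73]{mostow}
G.~D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies, vol.~78, Princeton University Press, 1973.

\bibitem[MS80]{MS}
G.~D. Mostow and Y.-T. Siu, \emph{A compact K\"ahler surface of negative curvature not covered by the ball}, Ann. of Math. (2) \textbf{112} (1980), 321--360.

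\bibitem[PY07]{PY}
G.~Prasad and S.-K. Yeung, \emph{Fake projective planes}, Invent. Math. \textbf{168} (2007), 321--370.

\bibitem[Sam86]{sampson}
J.~H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math., vol.~49, Amer. Math. Soc., 1986, pp.~125--134.

\bibitem[Siu80]{siu}
Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. (2) \textbf{112} (1980), 73--111.

\bibitem[Tho72]{thorpe}
J.~A. Thorpe, \emph{On the curvature tensor of a positively curved $4$-manifold}, Proceedings of the Thirteenth Biennial Seminar of the Canadian Mathematical Congress, Vol.~2, 1972, pp.~156--159.

\bibitem[Vil85]{ville}
M.~Ville, \emph{On $\frac14$-pinched $4$-dimensional Riemannian manifolds of negative curvature}, Ann. Global Anal. Geom. \textbf{3} (1985), 329--336.

\bibitem[YZ91]{YZ}
S.-T. Yau and F.~Zheng, \emph{Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. \textbf{103} (1991), 527--535.

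\end{thebibliography}

\end{document}
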